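\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathcal Y}
\newcommand{\X}{\mathcal X}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\op}{\mathord{\mathtt{[}}}
\newcommand{\cl}{\mathord{\mathtt{]}}}

\title[Schur-positivity of the $*$-operation]
{A proof of the Fomin--Fulton--Li--Poon conjecture on the $*$-operation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the $*$-operation of Fomin, Fulton, Li and Poon, on ordered pairs
of partitions, never decreases a Littlewood--Richardson coefficient. We also
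prove the extension to skew shapes conjectured by Bergeron, Biagioli and Rosas.
Both are special cases of one inequality, attached to an arbitrary two-colored
lattice staircase. For a straight staircase we recover the Schur log-concavity
theorems of Speyer and of Le and Nguyen.
\end{abstract}
\maketitle
\parskip=0pt
\tableofcontents
\parskip=6pt

\section{Introduction}

The work of Fomin, Fulton, Li and Poon \cite{FFLP} on eigenvalues and singular
values led them to two conjectures about products of Schur functions. One of
them, in which the parts of two partitions are sorted and dealt out alternately,
was proved by Lam, Postnikov and Pylyavskyy \cite{LPP}. The other is the subject
of this paper. It concerns the \emph{$*$-operation}
$(\mu,\nu)\mapsto(\mu,\nu)^*=(\lambda,\rho)$, defined by
\begin{equation}\label{defstar}
\begin{aligned}
 \lambda_k&:=\mu_k-k+\#\{j\geq1\mid \nu_j-j\geq\mu_k-k\},\\
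 \rho_j&:=\nu_j-j+1+\#\{k\geq1\mid \mu_k-k>\nu_j-j\}.
\end{aligned}
\end{equation}
Here partitions end with infinitely many zeros. If $\mu$ and $\nu$ have at most
$p$ nonzero parts, one gets the same result by restricting all indices to
$1,\dots,p$, as is done in \cite{FFLP,BBR}.

The \emph{Littlewood--Richardson coefficients} are defined by
$s_\mu s_\nu=\sum_\theta c_{\mu\,\nu}^\theta s_\theta$. A symmetric function is
\emph{Schur-positive} if all its coefficients in the Schur basis are nonnegative.
We refer to \cite{Mac,Sta} for standard notation.

\begin{conj}[{Fomin--Fulton--Li--Poon \cite[Conjecture 5.1]{FFLP}}]\label{fflp}
If $(\mu,\nu)^*=(\lambda,\rho)$, then $s_\lambda s_\rho-s_\mu s_\nu$ is
Schur-positive. That is, $c_{\mu\,\nu}^\theta\leq c_{\lambda\,\rho}^\theta$ for
all $\theta$.
\end{conj}

For instance $(33,0)^*=(21,21)$, and
\[
 s_{21}s_{21}-s_{33}=s_{42}+s_{411}+2s_{321}+s_{3111}+s_{222}+s_{2211}.
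\]
Bergeron, Biagioli and Rosas \cite{BBR} showed that the $*$-operation respects
inclusion of diagrams, and proposed a stronger statement.

\begin{conj}[{Bergeron--Biagioli--Rosas \cite[Conjecture 2.9]{BBR}}]\label{bbr}
Let $\alpha\subseteq\mu$ and $\beta\subseteq\nu$. If $(\mu,\nu)^*=(\lambda,\rho)$
and $(\alpha,\beta)^*=(\sigma,\tau)$, then
$s_{\lambda/\sigma}s_{\rho/\tau}-s_{\mu/\alpha}s_{\nu/\beta}$ is Schur-positive.
\end{conj}

They proved Conjecture \ref{fflp} for pairs of hooks and for pairs of two-row or
two-column shapes, and Conjecture \ref{bbr} for skew hooks and for a weak ribbon
paired with the empty shape. They also reduced Conjecture \ref{fflp} to a finite
check when $\nu$ is fixed and the height of $\mu$ is bounded. Multiplicity-free
products were studied further in \cite{AR,BGR}. More recently, Speyer \cite{Spe}
proved the Schur log-concavity conjecture of Lam, Postnikov and Pylyavskyy, and
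his theorem was extended in \cite{LN,Liu}. It compares pairs with the same sum
$\mu+\nu$ or, after conjugation, the same sum $\mu'+\nu'$. As the example above
shows, the $*$-operation preserves neither. To our knowledge, both conjectures
have remained open.

In this paper we prove Conjectures \ref{fflp} and \ref{bbr} in full. We first
express the $*$-operation through unions and intersections of translated
diagrams. This places it in a large family of operations, and we show that every
member of the family has the conjectured property.

\section{Combinatorial description of the $*$-operation and generalization}

The \emph{cell} $(x,y)\in\Z^2$ lies in column $x$ and row $y$, and rows are
numbered upwards, in the French way. An \emph{ideal} is a subset of $\Z^2$ that
is stable under moving left and moving down. To a partition $\mu$ we attach the
ideal
\[
 \widehat\mu:=\{(x,y)\in\Z^2\mid x\leq\mu_y\},\qquad
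 \text{where $\mu_y:=+\infty$ for $y\leq0$.}
\]
This is the diagram of $\mu$ together with all cells outside the positive
quadrant. We write $K+v$ for the translate of $K$ by $v$. The symbols $\cup$ and
$\cap$ always denote set operations.

A \emph{two-colored staircase} is a sequence $\Gamma=(u_j,w_j)_{j\in\Z}$ of pairs
of points of $\Z^2$, with $u_0=w_0=(0,0)$, such that from $j$ to $j+1$ one of the
two points stays fixed and the other advances by $(1,0)$ or by $(0,1)$. Thus
\[
 v_j:=u_j+w_j
\]
is a lattice path through the origin, with east and north steps, and each step is
colored $u$ or $w$. Define $(\mu,\nu)^\Gamma:=(\lambda,\rho)$ by
\begin{equation}\label{defgamma}
 \widehat\lambda:=\bigcup_{j\in\Z}(\widehat\mu-u_j)\cap(\widehat\nu+w_j),\qquad
 \widehat\rho:=\bigcup_{j\in\Z}(\widehat\mu-w_j)\cap(\widehat\nu+u_j).
\end{equation}

\begin{prop}\label{basic}
Formula \eqref{defgamma} defines two partitions. Both contain $\mu\cap\nu$ and
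are contained in $\mu\cup\nu$, and both increase weakly with $\mu$ and with
$\nu$, for inclusion.
\end{prop}

The $*$-operation comes from the zigzag staircase, with its horizontal steps in
one color and its vertical steps in the other.

\begin{prop}\label{zigzag}
If $u_j=(\lceil j/2\rceil,0)$ and $w_j=(0,\lfloor j/2\rfloor)$, then
$(\mu,\nu)^\Gamma=(\mu,\nu)^*$.
\end{prop}

Straight staircases give familiar operations.

\begin{prop}\label{straight}
Let $\psi:\Z\to\Z$ satisfy $\psi(0)=0$ and $\psi(j+1)-\psi(j)\in\{0,1\}$. If
$u_j=(j-\psi(j),0)$ and $w_j=(\psi(j),0)$, then $(\mu,\nu)^\Gamma=(\lambda,\rho)$
with
\[
 \lambda_k=\nu_k+\psi(\mu_k-\nu_k),\qquad \rho_k=\mu_k-\psi(\mu_k-\nu_k).
\]
\end{prop}

\section{Main results}

The following is proved in Section \ref{mainproof}.

\begin{theo}\label{main}
Let $\Gamma$ be any two-colored staircase, and let $\alpha\subseteq\mu$ and
$\beta\subseteq\nu$ be partitions. If $(\mu,\nu)^\Gamma=(\lambda,\rho)$ and
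$(\alpha,\beta)^\Gamma=(\sigma,\tau)$, then
\[
 s_{\lambda/\sigma}\,s_{\rho/\tau}-s_{\mu/\alpha}\,s_{\nu/\beta}
\]
is Schur-positive.
\end{theo}

By Proposition \ref{basic}, every pair $(\alpha,\alpha)$ is a fixed point, and in
particular $(0,0)^\Gamma=(0,0)$. Proposition \ref{zigzag} then gives the next
statement.

\begin{coro}\label{conjs}
Conjectures \ref{fflp} and \ref{bbr} hold for all pairs of shapes.
\end{coro}

Theorem \ref{main} was known for the staircases of Proposition \ref{straight} and
their transposes. The choice $\psi(j)=\max(j,0)$ is \cite[Theorem 5]{LPP}. For
general $\psi$ it is due to Speyer \cite[Corollary 1]{Spe} when $\alpha=\beta=0$
(see \cite{Liu} for this way of stating it), and to Le and Nguyen \cite{LN} for
skew shapes. We do not use these results, so we obtain new proofs of them.

The skew statement also has a consequence for the other classical groups. Their
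stable tensor product multiplicities are the \emph{Newell--Littlewood numbers}
\[
 N_{\mu\,\nu\,\theta}:=\sum_{\alpha,\beta,\gamma}
 c_{\alpha\,\beta}^\mu c_{\alpha\,\gamma}^\nu c_{\beta\,\gamma}^\theta
 =\sum_{\alpha\subseteq\mu\cap\nu}\langle s_{\mu/\alpha}s_{\nu/\alpha},s_\theta\rangle,
\]
see \cite{GOY}. Applying Theorem \ref{main} to each term of the last sum, as is
done in \cite{LN} for straight staircases, we get the following.

\begin{coro}
If $(\mu,\nu)^\Gamma=(\lambda,\rho)$, and in particular if
$(\mu,\nu)^*=(\lambda,\rho)$, then
$N_{\mu\,\nu\,\theta}\leq N_{\lambda\,\rho\,\theta}$ for all $\theta$.
\end{coro}

The proof of Theorem \ref{main} uses two earlier ideas. The first is to exchange
entries between two superimposed tableaux, as in the cell transfer of Lam and
Pylyavskyy \cite{LP} and the Temperley--Lieb immanants of Rhoades and Skandera
\cite{RS}. The second is the family of crystal operators that Nguyen and
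Pylyavskyy \cite{NP} define by interlacing the rows of two tableaux. The new
point is that these operators preserve the possibility of a one-directional
transfer, \emph{whatever the relative horizontal position of the two tableaux}.
We can therefore compare transfers at two neighboring positions. Doing this at
each step of $\Gamma$ writes the difference in Theorem \ref{main} as a telescoping
sum of Schur-positive terms.

\section{Proofs of the combinatorial properties}

\begin{proof}[\bf Proof of Proposition \ref{basic}]
Both unions in \eqref{defgamma} are ideals, and their term $j=0$ is
$\widehat\mu\cap\widehat\nu$. For $j\geq0$ the points $u_j,w_j$ have nonnegative
coordinates, so the $j$th terms lie in $\widehat\mu$. For $j\leq0$ they have
nonpositive coordinates, so the $j$th terms lie in $\widehat\nu$. An ideal lying
between $\widehat\mu\cap\widehat\nu$ and $\widehat\mu\cup\widehat\nu$ comes from a
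partition. Monotonicity is clear from the formula.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{zigzag}]
In the first union, the term $j=2h+1$ is contained in the term $j=2h$. In the
second, the term $j=2h$ is contained in the term $j=2h+1$. Hence
\[
 \widehat\lambda=\bigcup_{h}\bigl(\widehat\mu-(h,0)\bigr)\cap\bigl(\widehat\nu+(0,h)\bigr),
 \qquad
 \widehat\rho=\bigcup_{h}\bigl(\widehat\mu-(0,h)\bigr)\cap\bigl(\widehat\nu+(h+1,0)\bigr).
\]
Reading these row by row gives
\[
 \lambda_k=\max_{m\in\Z}\min(\nu_m,\ \mu_k-k+m),\qquad
 \rho_j=\max_{m\in\Z}\min(\mu_m,\ \nu_j-j+1+m).
\]
Let $\kappa$ be a partition, $c$ an integer, and
$a=\#\{m\geq1\mid\kappa_m-m\geq c\}$. Then $\kappa_m\geq c+m$ exactly when
$m\leq a$, and for $m>a$ we have $\kappa_m\leq\kappa_{a+1}\leq c+a$. So
$\max_m\min(\kappa_m,c+m)=c+a$. Taking $(\kappa,c)=(\nu,\mu_k-k)$ and
$(\kappa,c)=(\mu,\nu_j-j+1)$ gives \eqref{defstar}.
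\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{straight}]
We have $\lambda_k=\max_j\min(\mu_k-j+\psi(j),\,\nu_k+\psi(j))$. The first
argument decreases weakly in $j$, the second increases weakly, and they agree at
$j=\mu_k-\nu_k$. This gives $\lambda_k$. For $\rho_k$, replace $\psi(j)$ by
$j-\psi(j)$.
\end{proof}

\section{Transfers between pairs of tableaux}\label{transfers}

A \emph{shape} is a pair of ideals $I=(I^-,I^+)$ such that $I^-\subseteq I^+$ and
the \emph{diagram} $[I]:=I^+\setminus I^-$ is finite. The diagram is a translate
of an ordinary skew diagram, and $s_I$ denotes its skew Schur function. Unions,
intersections, inclusions and translations of shapes are taken componentwise.

We work in $n\geq2$ variables, with $n$ at least the total number of cells in the
pairs of shapes under study, so that no Schur function of that degree vanishes. A
\emph{tableau} $S$ of shape $I$ is a semistandard filling of $[I]$ with entries in
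$\{1,\dots,n\}$. Adding to $I^-$ the cells with entries at most $i$, we identify
$S$ with a chain of ideals
\[
 I^-=S^0\subseteq S^1\subseteq\dots\subseteq S^n=I^+,\qquad
 S^i\subseteq S^{i-1}+(0,1).
\]
These conditions are preserved by termwise union and intersection. So if $S$ and
$T$ are tableaux of shapes $I$ and $J$, then $S\cup T$ and $S\cap T$ are tableaux
of shapes $I\cup J$ and $I\cap J$. The \emph{weight} $\wt(S,T)$ is the vector whose
$i$th component counts the entries $i$ in $S$ and $T$ together. Two pairs $(S,T)$
and $(\tilde S,\tilde T)$ are \emph{equivalent} if
\[
 S\cup T=\tilde S\cup\tilde T\qquad\text{and}\qquad S\cap T=\tilde S\cap\tilde T.
\]
Equivalent pairs have the same weight.

A \emph{transfer} is a quadruple of shapes $t=(I,J;\tilde I,\tilde J)$ such that
\[
 I\cup J=\tilde I\cup\tilde J,\qquad I\cap J=\tilde I\cap\tilde J,\qquad
 I\subseteq\tilde I.
\]
It follows that $\tilde J\subseteq J$, and that $\tilde J$ is determined by the
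other three shapes. Let $\Y(t)$ be the set of pairs of tableaux of shape $(I,J)$
that are equivalent to some pair of shape $(\tilde I,\tilde J)$, and put
\[
 Y(t):=\sum_{(S,T)\in\Y(t)}x^{\wt(S,T)}.
\]
Every pair is equivalent to itself and to $(S\cup T,S\cap T)$. Hence
\begin{equation}\label{full}
 Y(t)=s_Is_J\qquad\text{if $\tilde I=I$ or $\tilde I=I\cup J$.}
\end{equation}

To describe $\Y(t)$ we use Gelfand--Tsetlin arrays. Translate all the shapes by a
common vector, so that their diagrams lie in a window $\{1,\dots,L\}^2$. For
$1\leq r\leq L$, let $a_r^i$ be the number of cells of $S^i$ in row $r$ of the
window. Put $a_r^i:=L$ for $r\leq0$ and $a_r^i:=0$ for $r>L$. Tableaux of shape $I$
then correspond to integer arrays, with prescribed $a^0$ and $a^n$, such that
\begin{equation}\label{GT}
 a_{r+1}^i\leq a_r^{i-1}\leq a_r^i\qquad(r\in\Z,\ 1\leq i\leq n).
\end{equation}
We call $p=(r,i)$ a \emph{position} of \emph{level} $i$, and write $a_p=a_r^i$. The
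\emph{boundary} consists of the levels $0$ and $n$. We write $p\prec q$ when
$a_p\leq a_q$ is one of the inequalities listed in \eqref{GT}, that is,
$(r+1,i)\prec(r,i-1)\prec(r,i)$. The array of $T$ is denoted by $b$.

For $p\prec q$, we say that $p$ and $q$ are \emph{linked} if
$\max(a_p,b_p)>\min(a_q,b_q)$. This can happen in two ways. Either $b_p>a_q$, and
the link is called \emph{positive}, or $a_p>b_q$. In the first case
$a_p\leq a_q<b_p\leq b_q$, so $a<b$ at both ends. In the second case $a>b$ at both
ends.

Given a transfer $t$, let $U$ be the set of boundary positions at which the values
prescribed by $I$ and by $\tilde I$ differ. Since $I\subseteq\tilde I$, we have
$a_p<b_p$ for all $p\in U$.

\begin{lemm}\label{links}
Let $t=(I,J;\tilde I,\tilde J)$ be a transfer.
\begin{itemize}
\item[\bf(1)] A pair of shape $(I,J)$ is in $\Y(t)$ if and only if no path of
positive links joins $U$ to a boundary position outside $U$.
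\item[\bf(2)] $Y(I,J;\tilde I,\tilde J)=Y(\tilde J,\tilde I;J,I)$.
\end{itemize}
\end{lemm}

\begin{proof}[\bf Proof]
Outside the window the chains of ideals are constant. So a pair of shape $(I,J)$ or
$(\tilde I,\tilde J)$ is equivalent to $(S,T)$ exactly when its arrays arise by
exchanging $a_p$ and $b_p$ for all $p$ in some set $C$ of positions. We may assume
that $a_p\neq b_p$ on $C$. Let $p\prec q$. If both or neither lie in $C$, the
corresponding inequalities still hold after the exchange. If exactly one lies in
$C$, they hold if and only if $a_p\leq b_q$ and $b_p\leq a_q$, that is, if and only
if $p$ and $q$ are not linked. Thus the exchange gives two tableaux exactly when $C$
is a union of connected components of the graph of links. The result has shape
$(I,J)$ when $C$ misses the boundary, and shape $(\tilde I,\tilde J)$ when $C$ meets
the boundary exactly in $U$. A component that meets $U$ has only positive links.
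This proves {\bf(1)}.

Now let $(S,T)\in\Y(t)$, and let $c$ be the number of components that miss the
boundary and on which $a\neq b$. The equivalence class of $(S,T)$ contains $2^c$
pairs of shape $(I,J)$ and $2^c$ pairs of shape $(\tilde I,\tilde J)$, all of the
same weight. So $Y(t)$ also enumerates the pairs of shape $(\tilde I,\tilde J)$ that
are equivalent to a pair of shape $(I,J)$. Reversing the order of the two tableaux
gives {\bf(2)}.
\end{proof}

Let $t^{\mathsf T}$ be the transfer obtained from $t$ by the reflection
$(x,y)\mapsto(y,x)$. For $D\subseteq\{1,\dots,m-1\}$, let $F_D$ be the sum of the
monomials $x_{i_1}\cdots x_{i_m}$ with $i_1\leq\dots\leq i_m$ and $i_j<i_{j+1}$ for
$j\in D$. These are linearly independent when $n\geq m$. Let $\omega$ be the linear
map that sends $F_D$ to $F_{\{1,\dots,m-1\}\setminus D}$. The function $s_\theta$ is
the sum of the $F_D$ over the descent sets of the standard tableaux of shape
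$\theta$ \cite[Theorem 7.19.7]{Sta}, and transposition complements these sets. So
$\omega s_\theta=s_{\theta'}$.

\begin{lemm}\label{transpose}
For every transfer $t$, we have $Y(t^{\mathsf T})=\omega\,Y(t)$.
\end{lemm}

\begin{proof}[\bf Proof]
Pairs of shapes $(I,J)$ and $(\tilde I,\tilde J)$ are equivalent exactly when they
have the same multiset of entries in each cell. So $(S,T)\in\Y(t)$ if and only if,
for some set $C$ of cells, exchanging what $S$ and $T$ hold in the cells of $C$
produces semistandard fillings of $[\tilde I]$ and $[\tilde J]$.

Call \emph{slots} the $m$ elements of the disjoint union of $[I]$ and $[J]$. Order
them by increasing $x-y$, breaking ties in any fixed way. The \emph{standardization}
of a filling of the slots renumbers its entries $1,\dots,m$ in increasing order,
equal entries being taken in the order of their slots. Consider two slots in adjacent
cells, whether or not they belong to the same diagram. If the cells are $c$ and
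$c+(1,0)$, the first slot precedes the second, so the truth of ``first entry $\leq$
second entry'' is unchanged by standardization. If they are $c$ and $c+(0,1)$, the
second slot precedes the first, so the truth of ``first entry $<$ second entry'' is
unchanged. Hence a filling lies in $\Y(t)$ if and only if its standardization does.

It follows that $Y(t)=\sum F_D$, summed over the standard pairs in $\Y(t)$, where $D$
is the set of $j$ such that the slot of $j+1$ precedes the slot of $j$. Reflection is
a bijection between the standard pairs in $\Y(t)$ and those in $\Y(t^{\mathsf T})$.
It changes the sign of $x-y$, so for $t^{\mathsf T}$ we may use the reverse order on
slots. Each $D$ is then replaced by its complement.
\end{proof}

\section{A Littlewood--Richardson rule for closed sets}\label{rule}

Fix two shapes $I$ and $J$. Given a pair $(S,T)$ of this shape, with arrays $a$ and
$b$, we interlace the rows by setting
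\[
 z_{2r-1}^i:=b_r^i,\qquad z_{2r}^i:=a_r^i .
\]
\emph{Line} $2r-1$ is row $r$ of $T$, and line $2r$ is row $r$ of $S$. Fix
$1\leq i<n$. The inequalities \eqref{GT} that involve level $i$ say that
$\ell_k\leq z_k^i\leq h_k$ for all $k$, where
\[
 \ell_k:=\max(z_k^{i-1},z_{k+2}^{i+1}),\qquad h_k:=\min(z_k^{i+1},z_{k-2}^{i-1}).
\]
Put $\varphi_k:=z_k^i-\ell_k$ and $\varepsilon_k:=h_k-z_k^i$. The number of entries $i$
in line $k$ that have an $i+1$ directly above them, in their own tableau, is
$g_k:=\max(0,z_{k+2}^{i+1}-z_k^{i-1})$, and
\begin{equation}\label{free}
 \varphi_k=z_k^i-z_k^{i-1}-g_k,\qquad \varepsilon_k=z_k^{i+1}-z_k^i-g_{k-2}.
\end{equation}
So $\varphi_k$ counts the entries $i$ of line $k$ with no $i+1$ directly above, and
$\varepsilon_k$ counts the entries $i+1$ with no $i$ directly below.

The \emph{$i$-word} of $(S,T)$ is the concatenation, for $k=1,2,\dots$, of the
\emph{blocks} $\cl^{\varepsilon_k}\,\op^{\varphi_k}$. Match its brackets in the usual
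way. The unmatched ones form a subword $\cl^{\varepsilon}\,\op^{\varphi}$, whose
\emph{type} is $(\varepsilon,\varphi)$. By \eqref{free},
\begin{equation}\label{weight}
 \wt_i(S,T)-\wt_{i+1}(S,T)=\varphi-\varepsilon.
\end{equation}
Replace this subword by one of any other type with the same sum. No unmatched bracket
lies between the two brackets of a matched pair, so the matching does not change. In
each block the matched $\cl$ come first, then the unmatched brackets, then the matched
$\op$. Each block therefore still has the form $\cl\cdots\cl\,\op\cdots\op$, with the
same length $h_k-\ell_k$. So the new word is the $i$-word of a unique pair that differs
from $(S,T)$ only at level $i$. The pairs so obtained form the \emph{$i$-string} of
$(S,T)$. We record two facts.
\begin{itemize}
\item[\bf(a)] The numbers $\ell_k$, $h_k$ and
$\kappa_k:=\min(\varphi_k,\varepsilon_{k+1})$ are constant on an $i$-string. Indeed,
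$\ell_k$ and $h_k$ do not involve level $i$, and $\kappa_k$ is the number of matched
pairs between blocks $k$ and $k+1$.
\item[\bf(b)] The map $(S,T)\mapsto(S,T+(1,0))$ sends $i$-strings to $i$-strings. This
is clear from the description of $\varphi_k$ and $\varepsilon_k$ by entries, which also
shows that strings do not depend on the window.
\end{itemize}
A set of pairs is \emph{closed} if it is a union of $i$-strings for every $i$. A pair is
\emph{Yamanouchi} if none of its $i$-words has an unmatched $\cl$. By \eqref{weight}, its
weight is then a partition.

\begin{prop}\label{LR}
If $\X$ is a closed set of pairs of shape $(I,J)$, then
\[
 \sum_{(S,T)\in\X}x^{\wt(S,T)}=
 \sum_{\substack{(S,T)\in\X\\ \text{\rm Yamanouchi}}}s_{\wt(S,T)}.
\]
\end{prop}

Our strings are those of the crystal operators of \cite{NP}. For the interleaving shapes
considered there, the proposition follows from the verification of Stembridge's axioms
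in that paper; see also \cite{NNW}. We need arbitrary shapes, and give a direct proof by
a sign-reversing involution in the manner of \cite{Gas,Ste}. The delicate point is the
choice of the index $i$.

\begin{proof}[\bf Proof of Proposition \ref{LR}]
Let $f$ be the left-hand side. By \eqref{weight}, changing the type
$(\varepsilon,\varphi)$ to $(\varphi,\varepsilon)$ exchanges $\wt_i$ and $\wt_{i+1}$, so
$f$ is symmetric. With $\Alt(\gamma):=\det(x_i^{\gamma_j})$ and
$\delta:=(n-1,\dots,1,0)$, we get
\[
 \Alt(\delta)\,f=\sum_{(S,T)\in\X}\Alt\bigl(\wt(S,T)+\delta\bigr).
\]
Since $s_\theta=\Alt(\theta+\delta)/\Alt(\delta)$, it is enough to show that the pairs
that are not Yamanouchi contribute zero.

On the pairs whose $i$-word has $\varepsilon>0$, let $\xi_i$ be the involution that
changes the type $(\varepsilon,\varphi)$ to $(\varphi+1,\varepsilon-1)$. It preserves
$\X$ and exchanges components $i$ and $i+1$ of $\wt+\delta$, so it changes the sign of
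$\Alt(\wt+\delta)$. It remains to choose, for each pair that is not Yamanouchi, an index
$i$ for which $\xi_i$ is defined, in such a way that the same index is chosen for the
image under $\xi_i$.

\emph{Step 1: two families of linear forms.} For the $i$-word, put
\[
 E(i,k):=\sum_{j\leq k}\varepsilon_j-\sum_{j<k}\varphi_j .
\]
This vanishes for $k\leq0$. There is an unmatched $\cl$ if and only if some $E(i,k)$ is
positive, and the first one then lies in the block with the least such $k$. The map
$\xi_i$ does not alter the word up to and including this bracket. Let
$Z_k^i:=\sum_{j\leq k}(z_j^i-z_j^0)$. By \eqref{free},
\[
 E(i,k)=A(i,k)+g_{k-1}=\max\bigl(A(i,k),B(i,k)\bigr),
\]
where
\begin{align*}
 A(i,k)&:=Z_k^{i+1}+Z_{k-1}^{i-1}-Z_k^i-Z_{k-1}^i,\\
 B(i,k)&:=Z_{k+1}^{i+1}+Z_{k-2}^{i-1}-Z_k^i-Z_{k-1}^i+z_{k+1}^0-z_{k-1}^0 .
\end{align*}
For $1\leq i\leq n-2$ we have
\begin{equation}\label{identity}
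 A(i+1,k+1)+B(i,k)=B(i+1,k)+A(i,k-1),
\end{equation}
because both sides equal
$Z_{k+1}^{i+2}+Z_{k-2}^{i-1}-Z_k^{i+1}-Z_{k-1}^i+z_{k+1}^0-z_{k-1}^0$.

Take a pair that is not Yamanouchi, and let $d$ be the least integer such that
$E(i,i+d)>0$ for some $i$. Write
\[
 A_i:=A(i,i+d),\qquad B_i:=B(i,i+d),\qquad H_i:=Z_{i+d}^i .
\]
Call $Z_k^l$ \emph{early} if $k-l<d$. The numbers $E(i,k)$ with $k-i<d$ depend only on
early values. So do $A_i-(H_{i-1}-H_i)$ and $B_i-(H_{i+1}-H_i)$. By \eqref{identity} and
the minimality of $d$,
\begin{equation}\label{back}
 A_{i+1}+B_i\leq0\qquad(1\leq i\leq n-2).
\end{equation}

\emph{Step 2: pivots.} For $0\leq j\leq n$ and $1\leq i<n$, let $\Delta(i,i):=0$ and
\[
 \Delta(j,i):=\begin{cases}A_{j+1}+\dots+A_i&\text{if $j<i$,}\\
 B_i+\dots+B_{j-1}&\text{if $j>i$.}\end{cases}
\]
Then $\Delta(j,i)-(H_j-H_i)$ depends only on early values. View $\Delta(j,i)$ as the
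weight of the direct walk from $j$ to $i$, where a step up to $l$ weighs $A_l$ and a step
down to $l$ weighs $B_l$. By \eqref{back}, a step followed by its reverse has nonpositive
weight. Hence, for $1\leq l,i<n$,
\begin{equation}\label{triangle}
 \Delta(j,l)+\Delta(l,i)\leq\Delta(j,i),
\end{equation}
with equality when $l$ lies weakly between $j$ and $i$.

Let $\Max(i)$ be the set of $j\in\{0,\dots,n\}$ that maximize $\Delta(j,i)$. Call $i$ a
\emph{pivot} if $\Max(i)$ does not contain $i$, but contains $i-1$ or $i+1$. A pivot
satisfies $E(i,i+d)=\max(A_i,B_i)>0$, so $\xi_i$ is defined.

Pivots exist. Indeed, some $i$ has $\max(A_i,B_i)>0$, and so $i\notin\Max(i)$. Take
$j\in\Max(i)$ as close to $i$ as possible, and let $l$ be the neighbor of $j$ in the
direction of $i$. Then $1\leq l<n$ and $l\notin\Max(i)$, so
$\Delta(j,l)=\Delta(j,i)-\Delta(l,i)>0$. For every $j'$, inequality \eqref{triangle} gives
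\[
 \Delta(j',l)\leq\Delta(j',i)-\Delta(l,i)\leq\Delta(j,i)-\Delta(l,i)=\Delta(j,l).
\]
Thus $j\in\Max(l)$ and $l\notin\Max(l)$, and $l$ is a pivot.

\emph{Step 3: stability.} Let $i$ be a pivot and apply $\xi_i$. The first unmatched $\cl$
lies in block $i+d$, so only values $Z_k^i$ with $k\geq i+d$ can change, and $E(i,i+d)$
stays positive. Therefore the early values, the integer $d$, and all $H_l$ with $l\neq i$
are unchanged. Both before and after the move, some $j_0\in\{i-1,i+1\}$ has
$\Delta(j_0,i)>0$. By \eqref{triangle}, for every $l$,
\[
 \Delta(i,l)<\Delta(j_0,i)+\Delta(i,l)\leq\Delta(j_0,l).
\]
So $i$ lies in no set $\Max(l)$, before or after. For fixed $l$, the numbers $\Delta(j,l)$
with $j\neq i$ all change by the same amount, which is zero unless $l=i$. Hence every
$\Max(l)$ is unchanged, and so is the set of pivots. Choosing the smallest pivot gives the
required index.
\end{proof}

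\section{Moving a transfer by one step}

Nguyen and Pylyavskyy \cite{NP} show that, for interleaving shapes, their operators
preserve the Temperley--Lieb type. The next statement is a one-sided analogue, which needs
no hypothesis on the relative position of the shapes.

\begin{prop}\label{closed}
For every transfer $t$, the set $\Y(t)$ is closed.
\end{prop}

\begin{proof}[\bf Proof]
Fix $1\leq i<n$. By Lemma \ref{links}, it is enough to show that the relation ``joined by
a path of positive links'', on the positions outside level $i$, is constant on each
$i$-string. Links that avoid level $i$ do not change, and no link has both ends in
level $i$. Put
\[
 P_r:=\{(r,i-1),\,(r+1,i+1)\}.
\]
The positions $p\prec(r,i)$ are those of $P_r$, and such a $p$ is positively linked to
$(r,i)$ when $b_p>a_r^i$. The positions $q\succ(r,i)$ are those of $P_{r-1}$, and such a
$q$ is positively linked to $(r,i)$ when $a_q<b_r^i$. In the notation of
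Section \ref{rule},
\[
 \max_{P_r}b=\ell_{2r-1},\qquad \max_{P_r}a=\ell_{2r},\qquad
 \min_{P_r}b=h_{2r+1},\qquad \min_{P_r}a=h_{2r+2}.
\]

First, the two members of $P_r$ are both positively linked to $(r,i)$ exactly when
$h_{2r+1}>a_r^i=\ell_{2r}+\varphi_{2r}$. They are both positively linked to $(r+1,i)$
exactly when $\ell_{2r}<b_{r+1}^i=h_{2r+1}-\varepsilon_{2r+1}$. So at least one of these
two things happens if and only if
\begin{equation}\label{first}
 \kappa_{2r}<h_{2r+1}-\ell_{2r}.
\end{equation}

Second, $(r,i)$ has positive links into both $P_r$ and $P_{r-1}$ exactly when
$\ell_{2r-1}>a_r^i=h_{2r}-\varepsilon_{2r}$ and
$h_{2r}<b_r^i=\ell_{2r-1}+\varphi_{2r-1}$. This is equivalent to
\begin{equation}\label{second}
 \kappa_{2r-1}>h_{2r}-\ell_{2r-1}.
\end{equation}
Choose once and for all $p_r\in P_r$ with $b$ maximal and $q_r\in P_{r-1}$ with $a$
minimal. When \eqref{second} holds, $(r,i)$ is positively linked to $p_r$ and to $q_r$.

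Now delete level $i$ from the graph of positive links. Add an edge between the two members
of $P_r$ whenever \eqref{first} holds, and an edge between $p_r$ and $q_r$ whenever
\eqref{second} holds. Each new edge replaces a path through level $i$. Conversely, any two
positions positively linked to the same $(r,i)$ are connected by new edges. So connectivity
among the remaining positions is unchanged. By fact {\bf(a)}, conditions \eqref{first} and
\eqref{second} are constant on the string, and hence so is the new graph.
\end{proof}

\begin{prop}\label{step}
Let $e$ be $(1,0)$ or $(0,1)$, and let $t=(I,J+e;\tilde I,\tilde J)$ be a transfer. Put
\[
 I^\circ:=I\cup(\tilde I\cap J),\qquad J^\circ:=J\cap(I\cup\tilde J).
\]
Then $t^\circ:=(I,J;I^\circ,J^\circ)$ is a transfer, and $Y(t^\circ)-Y(t)$ is
Schur-positive.
\end{prop}

\begin{proof}[\bf Proof]
We begin with a remark on ideals. Suppose that $\tilde G$ and $\tilde K$ have the same
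union and intersection as $G$ and $K+e$. Then
\[
 G^\circ:=G\cup(\tilde G\cap K)\qquad\text{and}\qquad K^\circ:=K\cap(G\cup\tilde K)
\]
have the same union and intersection as $G$ and $K$. Indeed, outside $K\setminus G$ the
sets $G^\circ$ and $K^\circ$ agree with $G$ and $K$. Since $K\subseteq K+e$, a cell of
$K\setminus G$ lies in exactly one of $\tilde G$ and $\tilde K$, and hence in exactly one of
$G^\circ$ and $K^\circ$.

Applied to inner and outer ideals, the remark shows that $t^\circ$ is a transfer. Next, let
\[
 \X:=\{(S,T)\text{ of shape }(I,J)\mid (S,T+e)\in\Y(t)\}.
\]
Suppose that $(S,T+e)$ is equivalent to a pair $(\tilde S,\tilde T)$ of shape
$(\tilde I,\tilde J)$. Then $S\cup(\tilde S\cap T)$ and $T\cap(S\cup\tilde T)$ are tableaux
of shapes $I^\circ$ and $J^\circ$. By the remark, applied at every level, they form a pair
equivalent to $(S,T)$. Thus $\X\subseteq\Y(t^\circ)$, and $Y(t^\circ)-Y(t)$ is the
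generating function of $\Y(t^\circ)\setminus\X$.

If $e=(1,0)$, then $\Y(t^\circ)$ and $\X$ are both closed, by Proposition \ref{closed} and
fact {\bf(b)}. Their difference is closed as well, and Proposition \ref{LR} shows that
$Y(t^\circ)-Y(t)$ is Schur-positive.

If $e=(0,1)$, we apply this to the reflected shapes, and find that
$Y((t^\circ)^{\mathsf T})-Y(t^{\mathsf T})$ is Schur-positive. By Lemma \ref{transpose}, its
image under $\omega$ is $Y(t^\circ)-Y(t)$, which is therefore Schur-positive too.
\end{proof}

\section{Proof of the main theorem}\label{mainproof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Consider the shapes
\[
 M:=(\widehat\alpha,\widehat\mu),\qquad N:=(\widehat\beta,\widehat\nu),\qquad
 \Lambda:=(\widehat\sigma,\widehat\lambda),\qquad R:=(\widehat\tau,\widehat\rho),
\]
and put $N_k:=N+v_k$. For large $k$, the point $v_k$ has nonnegative coordinates with sum
$k$, so $M\subseteq N_k$. In the same way $N_k\subseteq M$ for $k$ sufficiently negative.
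Truncate the unions in \eqref{defgamma} by setting
\[
 \Lambda_k:=u_k+\bigcup_{j\geq k}(M-u_j)\cap(N+w_j),\qquad
 R_k:=w_k+\bigcup_{j\geq k}(M-w_j)\cap(N+u_j).
\]
In both cases the term $j=k$ contributes $M\cap N_k$, and every term contributes a part
of $M$. So
\begin{equation}\label{sandwich}
 M\cap N_k\subseteq\Lambda_k\subseteq M,\qquad M\cap N_k\subseteq R_k\subseteq M,
\end{equation}
and
\begin{equation}\label{recursion}
\begin{aligned}
 \Lambda_k&=(M\cap N_k)\cup\bigl(\Lambda_{k+1}-(u_{k+1}-u_k)\bigr),\\
 R_k&=(M\cap N_k)\cup\bigl(R_{k+1}-(w_{k+1}-w_k)\bigr).
\end{aligned}
\end{equation}
In particular $\Lambda_k=R_k=M$ for large $k$, and all the $\Lambda_k$ and $R_k$ are shapes.
By \eqref{sandwich}, we have $\Lambda_k\cap N_k=R_k\cap N_k=M\cap N_k$. Hence
\begin{align*}
 t_k&:=(\Lambda_k,\ R_k\cup N_k;\ \Lambda_k\cup N_k,\ R_k),\\
 \bar t_k&:=(R_k,\ \Lambda_k\cup N_k;\ R_k\cup N_k,\ \Lambda_k)
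\end{align*}
are transfers: in each of them, both pairs have union $\Lambda_k\cup R_k\cup N_k$ and
intersection $\Lambda_k\cap R_k$. By Lemma \ref{links}{\bf(2)},
\[
 Y_k:=Y(t_k)=Y(\bar t_k).
\]

We claim that $Y_k-Y_{k+1}$ is Schur-positive. Exchanging the two colors exchanges $t_k$ and
$\bar t_k$, so we may assume that $u_{k+1}=u_k$ and $w_{k+1}=w_k+e$. Then $N_{k+1}=N_k+e$,
and \eqref{sandwich} and \eqref{recursion} give
\[
 \Lambda_k=\Lambda_{k+1},\qquad
 R_k\cup N_k=N_k\cup(R_{k+1}-e)=(R_{k+1}\cup N_{k+1})-e.
\]
Thus $t_{k+1}=(I,J+e;\tilde I,\tilde J)$, with $I=\Lambda_k$, $J=R_k\cup N_k$ and
$\tilde I=\Lambda_k\cup N_{k+1}$. Since
$N_{k+1}\cap R_k\subseteq N_{k+1}\cap M\subseteq\Lambda_{k+1}=\Lambda_k$, we find
\[
 I\cup(\tilde I\cap J)=\Lambda_k\cup(N_{k+1}\cap R_k)\cup N_k=\Lambda_k\cup N_k .
\]
A transfer is determined by its first three shapes, so $t_{k+1}^\circ=t_k$. The claim now
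follows from Proposition \ref{step}. This also shows that all the $t_k$ involve the same
number of cells, so that one value of $n$ serves for all $k$.

It remains to identify the two ends of the sequence. For large $k$ we have
$t_k=(M,N_k;N_k,M)$ with $M\subseteq N_k$. By \eqref{full},
\[
 Y_k=s_Ms_{N_k}=s_{\mu/\alpha}\,s_{\nu/\beta}.
\]
For $k$ sufficiently negative we have $N_k\subseteq M$. Then $N_k$ is contained in
$\Lambda_k$ and in $R_k$, so $t_k=(\Lambda_k,R_k;\Lambda_k,R_k)$. The terms omitted from
$\Lambda_k$ are redundant, because for $j<k$
\[
 (M-u_j)\cap(N+w_j)\subseteq N+w_k=N_k-u_k\subseteq\Lambda_k-u_k .
\]
Hence $\Lambda_k=\Lambda+u_k$, and likewise $R_k=R+w_k$. By \eqref{full},
\[
 Y_k=s_\Lambda s_R=s_{\lambda/\sigma}\,s_{\rho/\tau}.
\]
We conclude that
\begin{equation}\label{telescope}
 s_{\lambda/\sigma}\,s_{\rho/\tau}-s_{\mu/\alpha}\,s_{\nu/\beta}
 =\sum_{k\in\Z}(Y_k-Y_{k+1})
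\end{equation}
is a finite sum of Schur-positive functions.
\end{proof}

For example, take the $*$-operation with $\mu=33$ and $\nu=\alpha=\beta=0$. The outer
partitions of $\Lambda_k$ and $R_k$, and the functions $Y_k$, are as follows.
\[
\begin{array}{c|ccccc}
 k&0&1&2&3&4\\ \hline
 v_k&(0,0)&(1,0)&(1,1)&(2,1)&(2,2)\\
 \Lambda_k&21&32&32&33&33\\
 R_k&21&21&32&32&33\\
 Y_k&s_{21}s_{21}&s_{32}s_1&s_{32}s_1&s_{33}&s_{33}
\end{array}
\]
In this small case \eqref{full} applies to every $t_k$. In general, $\Y(t_k)$ may be a proper
subset of the pairs of its shape.

\section{Final remarks}

The proof gives a counting rule for $c_{\lambda\,\rho}^\theta-c_{\mu\,\nu}^\theta$, and for its
skew analogue. A horizontal step of $\Gamma$ contributes to \eqref{telescope} the number of
Yamanouchi pairs of weight $\theta$ in the set $\Y(t^\circ)\setminus\X$ of
Proposition \ref{step}. Here $t$ is $t_{k+1}$ or $\bar t_{k+1}$, according to the color of the
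step. A vertical step contributes the number of Yamanouchi pairs of weight $\theta'$ in the
corresponding set for the reflected shapes. By Lemma \ref{links}, membership in these sets is
decided by two connectivity tests in explicit graphs.

Corollary \ref{conjs} also settles the weaker statements raised at the end of \cite{BBR}. The
differences in both conjectures have nonnegative monomial coefficients. Writing $f_\mu$ for the
number of standard tableaux of shape $\mu$, and extracting the coefficient of a squarefree
monomial, we get
\[
 \binom{|\lambda|+|\rho|}{|\lambda|}f_\lambda f_\rho\ \geq\
 \binom{|\mu|+|\nu|}{|\mu|}f_\mu f_\nu
 \qquad\text{whenever $(\mu,\nu)^*=(\lambda,\rho)$.}
\]
Our argument is combinatorial, and it does not produce a natural map between the corresponding
tensor products of representations. It would be interesting to find one.

\begin{thebibliography}{99}

\bibitem{AR} O. Azenhas and M. Rosas, \emph{Multiplicity-free case of
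Fomin--Fulton--Li--Poon conjecture}, talk at the 66th S\'eminaire Lotharingien de
Combinatoire, Ellwangen.

\bibitem{BBR} F. Bergeron, R. Biagioli and M. Rosas, \emph{Inequalities between
Littlewood--Richardson coefficients}, arXiv:math/0403541.

\bibitem{BGR} R. Biagioli, V. Guerrini and S. Rinaldi, \emph{On a Schur positivity
conjecture in multiplicity-free cases}, talk at the 75th S\'eminaire Lotharingien de
Combinatoire, Bertinoro.

\bibitem{FFLP} S. Fomin, W. Fulton, C.-K. Li and Y.-T. Poon, \emph{Eigenvalues, singular
values, and Littlewood--Richardson coefficients}, Amer. J. Math. \textbf{127} (2005),
101--127.

\bibitem{GOY} S. Gao, G. Orelowitz and A. Yong, \emph{Newell--Littlewood numbers}, Trans.
Amer. Math. Soc. \textbf{374} (2021), 6331--6366.

\bibitem{Gas} V. Gasharov, \emph{A short proof of the Littlewood--Richardson rule},
European J. Combin. \textbf{19} (1998), 451--453.

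\bibitem{LPP} T. Lam, A. Postnikov and P. Pylyavskyy, \emph{Schur positivity and Schur
log-concavity}, Amer. J. Math. \textbf{129} (2007), 1611--1622.

\bibitem{LP} T. Lam and P. Pylyavskyy, \emph{Cell transfer and monomial positivity},
J. Algebraic Combin. \textbf{26} (2007), 209--224.

\bibitem{LN} T. Le and S. Nguyen, \emph{Skew hives, skew skeps, skew Schur log-concavity},
arXiv:2608.13544.

\bibitem{Liu} J. Liu, \emph{Convexity and Schur positivity}, arXiv:2612.49094.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, second
edition, Oxford University Press, 1995.

\bibitem{NNW} C. Nguyen, S. Nguyen and D. Woodruff, \emph{Shuffle tableaux,
Littlewood--Richardson coefficients, and Schur log-concavity}, arXiv:2506.00349.

\bibitem{NP} S. Nguyen and P. Pylyavskyy, \emph{Temperley--Lieb crystals},
arXiv:2402.18716.

\bibitem{RS} B. Rhoades and M. Skandera, \emph{Temperley--Lieb immanants}, Ann. Comb.
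\textbf{9} (2005), 451--494.

\bibitem{Spe} D. E. Speyer, \emph{L-log-concavity and a proof of the conjecture of Lam,
Postnikov and Pylyavskyy}, arXiv:2601.05007.

\bibitem{Sta} R. P. Stanley, \emph{Enumerative Combinatorics}, Vol.~2, Cambridge University
Press, 1999.

\bibitem{Ste} J. R. Stembridge, \emph{A concise proof of the Littlewood--Richardson rule},
Electron. J. Combin. \textbf{9} (2002), Note 5.

\end{thebibliography}
\end{document}
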